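\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{RK}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sn}{\mathbb S^n}
\newcommand{\Hy}{\mathbb H}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cE}{\mathcal E}

\begin{document}

\title[Compactness and uniqueness for CCE manifolds]{Compactness and uniqueness for conformally compact Einstein manifolds without bounds on the conformal infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove compactness and uniqueness theorems for conformally compact Einstein manifolds of dimension $d\ge4$ in which no norm of the boundary metric is controlled. If a conformal class is the infinity of one almost hyperbolic, asymptotically Einstein collar, then every Einstein filling of the class contains an almost isometric copy of that collar, apart from a layer whose width depends only on $d$. This replaces the $C^6$ hypothesis in the compactness theorem of Chang, Ge, Jin and Qing. As an application, a simply connected filling with sectional curvature close to $-1$ is the only filling of its conformal infinity, among all topologies. The conformal spheres covered by this result can have arbitrarily negative Yamabe constant and can lie at arbitrarily large quasiconformal distance from the round sphere.
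\end{abstract}

\maketitle

\section{Introduction and statement of results}

\subsection{Introduction}
Let $\overline X$ be a compact connected manifold of dimension $d=n+1\ge4$, with interior $X$ and boundary $M$. A smooth metric $g^+$ on $X$ is \emph{conformally compact Einstein} (CCE) if $\Ric[g^+]=-ng^+$ and $\rho^2g^+$ extends to a $C^2$ metric on $\overline X$, where $\rho$ is a defining function of $M$. We assume that the induced metric $h$ on $M$ is smooth, and call $(X,g^+)$ a \emph{filling} of its conformal infinity $(M,[h])$. Two fillings are identified if there is an isometry between them which extends continuously to the identity of $M$.

Chang, Ge, Jin and Qing \cite{CGJQ}, extending \cite{CGQ}, studied fillings $g_i^+$ on a fixed manifold whose boundary metrics $h_i$ are compact in $C^6$, have nonnegative scalar curvature, and have Yamabe constants bounded below by a positive number. They proved that the adapted compactifications are compact in $C^{3,\gamma}$ if either $\int|W|^{d/2}$ is small or the Yamabe constants are close to that of the round sphere $(\Sn,h_c)$. Using the rigidity of hyperbolic space \cite{Q,DJ,LQS}, they deduced that the Graham--Lee metrics \cite{GL} are the only fillings for $h$ in a $C^6$ neighborhood of $h_c$.

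Since then, Chang, Yang and Zhang \cite{CYZ} have obtained uniqueness near long cylinders $\mathbb S^1\times\mathbb S^{n-1}$. In dimension four, Chang and Ge \cite{CG} and Loren \cite{Lo} have replaced the smallness assumption by other hypotheses, in particular on the topology. This rests on Liouville theorems for Einstein metrics with Euclidean conformal infinity; see also \cite{LW,CG2,MWYZ}. For Berger spheres, G. Li \cite{Li} has studied uniqueness among nonpositively curved fillings.

The compactness results above start from a bound for the boundary metric in a strong norm. In this paper we show that such a bound is not needed. It is enough to know \emph{one} good metric near infinity, and this metric then controls all fillings.

\subsection{Statement of results}
We fix $\mu=5/2$, so that $2<\mu<n$, and write $|k|_m=\sum_{j\le m}|\nabla^jk|$. For a metric $h$ with Schouten tensor $A_h$, put
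\[
g_h=\rho^{-2}(d\rho^2+h-\rho^2A_h).
\]

\begin{defi}\label{def}
An \emph{$\eps$-collar} is a smooth metric $g_0=dr^2+g_r$ on $[0,\infty)\times M$, with $M$ closed, such that
\begin{gather*}
|\nabla^2r-g_r|\le\eps,\qquad |Rm-Rm_{-1}|_{10}\le\eps,\qquad \inj\ge\min\{r,1/\eps\},\\
|\Ric+ng_0|_{10}\le\eps e^{-\mu r}.
\end{gather*}
Here $Rm_{-1}$ is the tensor of constant curvature $-1$. The collar has \emph{conformal infinity} $(M,[h])$ if the complement of a compact set can be identified with $(0,\rho_0)\times M$ so that $|g_0-g_h|_{10}=O(\rho^\mu)$.
\end{defi}

The last condition is purely qualitative. No bound is imposed on $h$, on $\rho_0$, or on the implied constant.

\begin{theo}\label{collar}
There are $\eps_0,R_0>0$, depending only on $d\ge4$, with the following property. Let $g_0$ be an $\eps_0$-collar with conformal infinity $(M,[h])$, and let $(X,g^+)$ be any filling of $(M,[h])$. Then there is a diffeomorphism $\Psi$ of $\{r>R_0\}$ onto the complement of a compact subset of $X$, inducing the identity on $M$, such that
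\[
|\Psi^*g^+-g_0|_4\le\tfrac12e^{-\mu(r-R_0)}.
\]
\end{theo}

This gives the following compactness theorem, in which the topology is allowed to vary.

\begin{theo}\label{compact}
Let $M$ be connected. Let $g_{0,i}$ be $\eps_0$-collars with conformal infinities $(M,[h_i])$, converging smoothly on compact sets to a metric $g_0$. Assume that $Y_*>0$, where either
\begin{enumerate}[\rm(a)]
\item $Y_*=\liminf Y(M,[h_i])$, or
\item $g_0$ has a conformal infinity $(M,[h])$, and $Y_*=Y(M,[h])$.
\end{enumerate}
Let $(X_i,g_i^+)$ be any fillings of $(M,[h_i])$, and let $\Psi_i$ be given by Theorem \ref{collar}. Then the cores $X_i\setminus\Psi_i(\{r>R_0+1\})$ have uniformly bounded diameter and are uniformly noncollapsed. Moreover, there is $\delta_0=\delta_0(d)>0$ such that if either
\begin{enumerate}
\item[$(1')$] $\int_{X_i}|W|^{d/2}\,dv_{g_i^+}<\delta_0Y_*^{n/2}$ for all $i$, or
\item[$(1'')$] $Y_*>Y(\Sn,[h_c])-\delta_0$,
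\end{enumerate}
then a subsequence, based in the cores, converges in the pointed $C^\infty$ Cheeger--Gromov topology to a complete Einstein manifold $X_\infty$. Along this subsequence $X_i$ is diffeomorphic to $X_\infty$. In case {\rm(b)} the limit is a filling of $(M,[h])$.
\end{theo}

\begin{RK}
Such collars exist whenever $h_i$ converges in $C^3$ (Lemma \ref{C3}). So the hypotheses of \cite[Theorem 1.2]{CGJQ} imply ours, up to the choice of $\delta_0$. In case (b), however, the classes $[h_i]$ need not converge, and their Yamabe constants may tend to $-\infty$; see Theorem \ref{examples}. For this reason the conclusion concerns the Einstein metrics themselves. We do not reprove the $C^{3,\gamma}$ convergence of the adapted compactifications which \cite{CGJQ} obtains for $C^6$ data.
\end{RK}

Our main application is a global uniqueness theorem. Its hypothesis concerns a single filling, and nothing is assumed about the competitors.

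\begin{theo}\label{unique}
For each $d\ge4$ there is $\eps>0$ such that a simply connected CCE manifold of dimension $d$ with $\sup|W|\le\eps$ is the only filling of its conformal infinity.
\end{theo}

The Graham--Lee metrics satisfy this hypothesis when $h$ is $C^{2,\alpha}$ close to $h_c$, so Theorem \ref{unique} contains \cite[Theorem 1.3]{CGJQ}. It also extends to nontrivial fundamental groups. Call a nonempty compact set $K\subset X$ an \emph{$(L,\delta)$-thin core} if its preimage in the universal cover is convex, and $K\cap B(z,s)$ can be covered by $Le^{\delta s}$ unit balls for all $z\in X$ and $s\ge1$. Theorem \ref{unique} is the case of the next result in which $K$ is a point. For long cylinders, $K$ is a closed geodesic.

\begin{theo}\label{thin}
Given $d\ge4$, $L\ge1$ and $0\le\delta<n(n-2)/(n+2)$, there is $\eps>0$ such that the following holds. A CCE manifold with $\sup|W|\le\eps$, $\inj\ge1/\eps$ and an $(L,\delta)$-thin core is the only filling of its conformal infinity.
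\end{theo}

\begin{coro}\label{cor}
Let $M$ be simply connected and $Y_*=Y(M,[h])>0$. If one filling of $(M,[h])$ satisfies $(1')$ or $(1'')$, with $\delta_0(d)$ sufficiently small, then there is no other filling.
\end{coro}

Our last result shows that Theorem \ref{unique} is not confined to a neighborhood of the round class, even in the $C^0$ topology and modulo diffeomorphisms. A homeomorphism $f\in W^{1,n}_{loc}$ is $\mathcal K$-quasiconformal if $|df|^n\le\mathcal K|J_f|$ almost everywhere.

\begin{theo}\label{examples}
For all $d\ge4$, $\eps>0$ and $\mathcal K\ge1$, there is a CCE metric on the ball with $\sup|W|<\eps$ whose conformal infinity $(\Sn,[h])$ has $Y(\Sn,[h])<-\mathcal K$ and admits no $\mathcal K$-quasiconformal homeomorphism onto $(\Sn,h_c)$. It can be chosen arbitrarily close to the hyperbolic metric on any given compact set.
\end{theo}

\begin{RK}
The bound on the injectivity radius in Theorem \ref{thin} cannot be dropped, by the examples of Hawking and Page \cite{HP}. The theorem also fails for $\delta=n-1$. Indeed, let $N$ be a closed hyperbolic $n$-manifold with large injectivity radius and a nontrivial isometry. The metric $ds^2+\cosh^2s\,g_N$ fills $N\sqcup N$, and twisting one boundary identification by the isometry gives a second filling. We do not know the optimal range of $\delta$. Our constants are not explicit, and we have not been able to decide whether negative sectional curvature suffices in Theorem \ref{unique}.
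\end{RK}

Theorem \ref{collar} is proved by induction on scales, moving inward from infinity. Suppose that $g^+$ is close to the collar for $r>R$. A volume estimate shows that $g^+$ is almost hyperbolic on large balls about the level $r=R$. We can therefore extend the comparison map further inward, and a linear estimate restores the decay. The size of the boundary metric affects only the level at which the induction starts. The scheme resembles the compactness method of Avellaneda and Lin \cite{AL}. The volume estimate adapts the argument of \cite{DJ,LQS,CG}, in the distributional form given for $d=4$ in \cite{MWYZ} (see also \cite{Lo}).

Section \ref{S2} collects the linear estimates, and Section \ref{S3} contains the volume estimate. Theorem \ref{collar} is proved in Section \ref{S4}, Theorem \ref{compact} in Section \ref{S5}, and the uniqueness results in Section \ref{S6}. The examples are constructed in Section \ref{S7}.

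\section{Preliminaries}\label{S2}

From now on, Einstein means $\Ric=-ng$. Hyperbolic space $\Hy$ is the half-space with metric $g_\Hy=y^{-2}(dy^2+dx^2)$, and $V(t)$ is the volume of a hyperbolic ball of radius $t$. We fix $\alpha\in(0,1)$. For a weight $\omega>0$, the space $C^{m,\alpha}_\omega$ has norm $\sup_z\omega(z)^{-1}\|k\|_{C^{m,\alpha}(B(z,1/2))}$.

\subsection{Fillings and collars}
Let $g^+$ be a filling and let $h$ be any smooth representative of its conformal infinity. By \cite[Theorem A]{CDLS}, there are collar coordinates, equal to the identity on $M$, in which $g^+=\rho^{-2}(d\rho^2+h_\rho)$ with $h_\rho$ polyhomogeneous. The expansion of $h_\rho$ \cite{FG} gives
\begin{equation}\label{FG}
|g^+-g_h|_m=O(\rho^3)\quad\text{for every }m.
\end{equation}
On a collar with a conformal infinity, $r=-\log\rho+O(1)$.

Consider $\eps_i$-collars with $\eps_i\to0$, and points $z_i$ with $r(z_i)\to\infty$. A subsequence converges to $\Hy$ in the pointed $C^{10}$ topology. Moreover, $r-r(z_i)$ converges in $C^1$ to a function $t$ with $|\nabla t|=1$ and $\nabla^2t=g_\Hy-dt^2$. Thus $t=-\log y$ in suitable half-space coordinates.

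\begin{lemm}\label{C3}
If smooth metrics $h_i$ converge in $C^3(M)$, then they are the conformal infinities of $\eps_0$-collars which converge smoothly on compact sets.
\end{lemm}

\begin{proof}
Let $J_\rho$ be mollification at scale $\rho$, defined by a partition of unity and a kernel with vanishing first and second moments. Take
\[
g_{0,i}=\rho^{-2}(d\rho^2+J_\rho h_i-\rho^2J_\rho A_{h_i}).
\]
For $j\le2$, the $j$-th tangential derivatives of $J_\rho h_i-h_i$ are $O(\rho^{3-j})$, and $J_\rho A_{h_i}-A_{h_i}=O(\rho)$. Mollifying a $C^1$ quantity gives one whose derivatives of positive order with respect to $\rho\partial_\rho,\rho\partial_x$ are $O(\rho)$. The computation which determines the coefficient $-A_h$ therefore gives $|\Ric+ng_{0,i}|_{10}\le C\rho^3$, uniformly in $i$. Now take $r=\log(\rho_0/\rho)$ with $\rho_0$ small.
\end{proof}

We call a complete Einstein manifold \emph{$\eps$-pinched} if $|W|\le\eps$. For small $\eps$, its sectional curvatures are $-1+O(\eps)$. Elliptic estimates on the universal cover give $|W|_m\le C_m\eps$.

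\subsection{The gauged Einstein equation}
Given a background metric $g_0$, let
\[
\cE(g)=\Ric[g]+ng-\tfrac12\mathcal L_{\mathcal V}g,\qquad \mathcal V^c=g^{ab}(\Gamma[g]-\Gamma[g_0])^c_{ab}.
\]
The field $\mathcal V$ vanishes exactly when the identity map from $g$ to $g_0$ is harmonic. The operator $\cE$ is quasilinear and elliptic. Its linearization at $g_0$ is $\frac12P$, where $P=\Delta_L+2n$. If $\cE(g)=0$, the Bianchi identity gives $\Delta\mathcal V+\Ric(\mathcal V)=0$. Hence $g$ is Einstein if it is complete, its Ricci curvature lies between negative constants, and $\mathcal V$ is bounded (compare \cite[Lemma 2.2]{GL}).

We use two results of Lee \cite[Theorem C, Propositions D and 5.2]{Lee}.
\begin{enumerate}
\item[(L1)] On an asymptotically hyperbolic manifold of class $C^{2,\alpha}$, and for $0<\beta<n$, the map $P:C^{2,\alpha}_{\rho^\beta}\to C^{0,\alpha}_{\rho^\beta}$ is Fredholm of index zero. Its kernel is the $L^2$ kernel.
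\item[(L2)] On $\Hy$, the Green kernel of $P$ is $O(e^{-(n-\kappa)\dist})$ at distances $\ge1$, for every $\kappa>0$.
\end{enumerate}
The integral of $y^\beta$ over the sphere of radius $t$ about $z$ is at most $C(1+t)e^{\max\{\beta,n-\beta\}t}y(z)^\beta$. So by (L2), Green's formula with cutoff functions, and the Schauder estimates,
\begin{equation}\label{iso}
P:C^{m+2,\alpha}_{y^\beta}(\Hy)\to C^{m,\alpha}_{y^\beta}(\Hy)\quad\text{is an isomorphism for }0<\beta<n.
\end{equation}

\begin{lemm}\label{linear}
Given $0<\beta<n$, there are $\eps,C>0$ with the following property. Let $\mathcal P$ be a second order operator with continuous coefficients which are uniformly within $\eps$ of those of $P$. Let $k$ be a $C^2$ symmetric tensor with $k=O(e^{-\beta r})$.
\begin{enumerate}[\rm(a)]
\item On the region $\{r>R\}$ of an $\eps$-collar,
\[
\sup e^{\beta(r-R)}|k|\le C\big(\sup|k|+\sup e^{\beta(r-R)}|\mathcal Pk|\big).
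\]
\item On a simply connected $\eps$-pinched manifold, with $r$ the distance from a point,
\[
\sup e^{\beta r}|k|\le C\sup e^{\beta r}|\mathcal Pk|.
\]
\end{enumerate}
\end{lemm}

\begin{proof}
Otherwise there are counterexamples with $\eps_i\to0$, whose left sides equal $1$ and whose suprema on the right tend to $0$. Choose $z_i$ at which the weighted size of $k_i$ is at least $1/2$. In case (a) this forces $r(z_i)-R_i\to\infty$. By interior $W^{2,p}$ estimates, a subsequence of $k_i/|k_i(z_i)|$ converges to a nonzero solution of $Pk=0$ on $\Hy$. The function $r-r(z_i)$ converges either to $-\log y$ or, up to a constant, to the distance from a point. In both cases $|k|\le Cy^\beta$ in suitable coordinates. This contradicts \eqref{iso}.
\end{proof}

\begin{lemm}\label{gauge}
There are $\eta_1,C>0$, depending only on $d$, such that the following holds for $\eps,\eta\le\eta_1$ and $R\ge2$. Let $\Phi$ be a smooth embedding of the region $\{r>R\}$ of an $\eps$-collar into an Einstein manifold $(X,g^+)$. Suppose that $k=\Phi^*g^+-g_0$ satisfies $|k|_3\le\eta$ and $|k|_3=O(e^{-\mu r})$. Then there is an embedding $\Psi:\{r>R+4\}\to X$ such that $\dist(\Psi,\Phi)\to0$ as $r\to\infty$, and
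\[
|\Psi^*g^+-g_0|_4\le C(\eta+\eps)e^{-\mu(r-R)}.
\]
\end{lemm}

\begin{proof}
Let $\omega=\min\{1,Ae^{-\mu r}\}$, with $A$ so large that $|k|_3\le\eta\omega$. Since $\Delta r\ge\mu$, the function $\omega$ is weakly superharmonic. Let $\mathcal J=\nabla^*\nabla-\Ric$ act on vector fields. For $f$ supported in $\{r>R+1\}$, solve $\mathcal J\xi=f$ with $\xi=0$ at $r=0$, by exhaustion. Kato's inequality and the maximum principle give $|\xi|\le\omega\sup(|f|/\omega)$. By the Schauder estimates, this solution operator is bounded from $C^{1,\alpha}_\omega$ to $C^{3,\alpha}_\omega$ on $\{r\ge R+1\}$, independently of $A$.

The tension field of $\varphi=\exp\xi$, as a map from $\Phi^*g^+$ to $g_0$, has the form $-\mathcal J\xi+\mathcal N(\xi)$. In the above norms, $\|\mathcal N(0)\|\le C\eta$, and $\mathcal N$ has Lipschitz constant $C\eta$ on a ball of radius $C\eta$. Let $\chi$ be a cutoff function supported in $\{r>R+1\}$ and equal to $1$ on $\{r\ge R+2\}$. The contraction principle solves $\mathcal J\xi=\chi\mathcal N(\xi)$ with $\|\xi\|_{C^{3,\alpha}_\omega}\le C\eta$, and $\xi$ is smooth by elliptic regularity.

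Put $\Psi=\Phi\circ\varphi^{-1}$ and $k'=\Psi^*g^+-g_0$ on $\{r>R+3\}$. Then
\begin{equation}\label{gauged}
\cE(g_0+k')=0,\qquad \|k'\|_{C^{2,\alpha}_\omega}\le C\eta.
\end{equation}
Hence $\mathcal Pk'=-2(\Ric[g_0]+ng_0)$, where $\mathcal P=2\int_0^1D\cE(g_0+sk')\,ds$ has coefficients within $C\eta$ of those of $P$. Lemma \ref{linear}(a) bounds $|k'|$. Interior Schauder estimates then bound its derivatives.
\end{proof}

\subsection{Two results on Einstein manifolds}
Let $(X,g)$ be complete and Einstein. The following constants depend only on $d$.
\begin{enumerate}
\item[(R1)] (Anderson \cite[Theorem 3.2]{A90}.) There is $\kappa>0$ such that, if $\vol B(q,1)\ge(1-\kappa)V(1)$ for all $q\in B(p,2)$, then the curvature and its derivatives are bounded, and the injectivity radius is bounded below, at $p$.
\item[(R2)] There is $\kappa>0$ such that, if $\int_{B(p,1)}|W|^{d/2}\le\kappa'\vol B(p,1)$ with $\kappa'\le\kappa$, then $|W|(p)\le C(\kappa')^{2/d}$. This is the usual $\eps$-regularity theorem \cite{A89}, obtained by Moser iteration with the volume-normalized Sobolev inequality of \cite{SC}.
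\end{enumerate}
Suppose that $\vol B(q_i,t)/V(t)\to1$ for every $t$ and every sequence $q_i\in X_i$ at bounded distance from $p_i$. Then (R1) and the equality case of Bishop's inequality show that $(X_i,p_i)$ converges smoothly to $\Hy$.

\section{Rigidity at infinity}\label{S3}

\subsection{A volume estimate}
Let $(\Omega,h)$ be of one of the following two types.
\begin{enumerate}[(I)]
\item $\Omega$ is closed and connected, and $Y(\Omega,[h])>0$. We put
\[
\Theta=\big(Y(\Omega,[h])/Y(\Sn,[h_c])\big)^{n/2}.
\]
\item $\Omega=\R^n\setminus\Lambda$ with the flat metric. Here $\Lambda$ is compact, possibly empty, and its $\sigma$-neighborhood has volume $O(\sigma^{n-\delta})$ for some $\delta<n(n-2)/(n+2)$. We put $\Theta=1$.
\end{enumerate}
In this section the defining function is called $y$. Let $U\subset(0,\infty)\times\Omega$ be a connected open set such that, for each $\Omega'\Subset\Omega$, it contains $(0,y_0)\times\Omega'$ for some $y_0>0$. Let $g$ be a $C^2$ metric on $U$ with $|g-g_h|_1=O(y^\mu)$, locally uniformly in $x\in\Omega$.

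\begin{lemm}\label{volume}
Let $(X_i,g_i)$ be complete Einstein manifolds. Let $\Phi_i:U_i\to X_i$ be embeddings of open sets exhausting $U$, with $\Phi_i^*g_i\to g$ in $C^2_{loc}$. Let $p_i\in X_i$ stay at bounded distance from $\Phi_i(z_0)$ for some $z_0\in U$. Then, along a subsequence,
\begin{equation}\label{vol}
\liminf_{t\to\infty}\,\liminf_{i\to\infty}\frac{\vol\big(B(p_i,t)\cap\Phi_i(U_i)\big)}{V(t)}\ge\Theta .
\end{equation}
Consequently $\liminf_i\vol B(p_i,t)/V(t)\ge\Theta$ for every $t>0$.
\end{lemm}

\begin{proof}
The last assertion follows from \eqref{vol}, applied to arbitrary subsequences, and the Bishop--Gromov inequality.

Pass to a subsequence so that $\dist(p_i,\Phi_i(\cdot))$ converges locally uniformly to a $1$-Lipschitz function $D\ge0$. As the $\Phi_i$ are embeddings, $D$ has at most one zero. From every $z\in U$ issues a unit speed geodesic $\gamma$ along which $D$ decreases at unit rate; it is a limit of minimizing geodesics to $p_i$. It continues until it reaches the zero of $D$ or leaves every compact subset of $U$, and its length is at most $D(z)$. The estimates below hold for small $y$, locally uniformly in $x$.

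\smallskip
\emph{Step 1: $\gamma$ is almost vertical.}
The field $\nu=\nabla y/|\nabla y|$ satisfies $\nabla\nu=-(\mathrm{Id}-\nu\otimes\nu)+O(y^2)$. Let $\vartheta\in[0,\pi]$ be the angle between $\dot\gamma$ and $\nu$. Use the parameter $\sigma=\int y\,dt$ along $\gamma$, and put $\kappa=y^{-1}\sin\vartheta$. Almost everywhere,
\[
\frac{dy}{d\sigma}=\cos\vartheta+O(y^2),\qquad
\frac{d\vartheta}{d\sigma}=\kappa+O(y),\qquad
\frac{d\kappa}{d\sigma}=O(1).
\]
There is $\sigma_0>0$, independent of $y(z)$ when this is small, such that $\gamma$ is defined for $0\le\sigma\le\sigma_0$. Indeed, on this interval $\gamma$ stays in a region where $D$ has no zero, and it cannot reach $y=0$ in finite time.

Since $\vartheta\in[0,\pi]$, the last two equations give $\kappa\le C$, that is, $\sin\vartheta\le Cy$. If $\vartheta$ were initially near $\pi$, then $y$ would decrease at rate at least $1/2$ on a fixed $\sigma$-interval. This is impossible for small $y(z)$. Hence $\vartheta=O(y)$ at $z$. Where $D$ is differentiable we have $\nabla D=-\dot\gamma$. Therefore, almost everywhere,
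\begin{equation}\label{vertical}
\partial_xD=O(1),\qquad y\partial_yD=-1+O(y^2).
\end{equation}

Let $s=(n-2)/2$, $F=(2\cosh D)^{-s}$ and $u=y^{-s}F$. By \eqref{vertical}, $D+\log y$ is bounded and $y\partial_yu=O(y^2)$. As $y\to0$, $u$ converges locally uniformly to the positive, locally Lipschitz function $w=\lim(ye^D)^{-s}$.

\smallskip
\emph{Step 2: a differential inequality for $w$.}
Put $p=(n+2)/(n-2)$. On $X_i$, the Laplace comparison theorem gives $\Delta\cosh d_i\le(n+1)\cosh d_i$ weakly, where $d_i=\dist(p_i,\cdot)$. We apply the chain rule on $X_i$ and pass to the limit. This gives, in the sense of distributions,
\begin{equation}\label{Fineq}
-\Delta_gF-s(n-s)F\le n(n-2)F^p .
\end{equation}
Let $\ell=\log y$ and $L_h=-\Delta_h+\frac{n-2}{4(n-1)}R_h$. Test \eqref{Fineq} with $\zeta=y^s\chi(\ell)\varphi(x)$, where $\chi,\varphi\ge0$ are smooth with compact support. We have $dv_g=y^{-n}(1+O(y^2))\,d\ell\,dv_h$ and
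\[
-\Delta_g\zeta-s(n-s)\zeta=y^s\Big[-(\chi''-2\chi')\varphi+y^2\chi L_h\varphi+O\big(y^2(|\chi'|+|\chi''|)+y^\mu\chi\big)\Big].
\]
Since $2s-n=-2$, the first term contributes
\[
-\iint u\,(y^{-2}\chi')'\varphi\,d\ell\,dv_h=\iint y^{-2}(\partial_\ell u)\chi'\varphi\,d\ell\,dv_h=O\Big(\int|\chi'|\Big),
\]
up to an error $O(\int|\chi'|+|\chi''|)$ from the volume form. Take $\int\chi=1$, let $\int(|\chi'|+|\chi''|)\to0$, and let the support of $\chi$ go to $-\infty$. As $\mu>2$, we obtain
\begin{equation}\label{wineq}
L_hw\le n(n-2)w^p\quad\text{weakly on }\Omega.
\end{equation}

\smallskip
\emph{Step 3: the volume.}
Over $\Omega'\Subset\Omega$ and for small $y$, the set $\{D<t\}$ is given by $y>(1+o(1))e^{-t}w^{-1/s}$ as $t\to\infty$. This region has volume $(1+o(1))\frac{e^{nt}}n\int_{\Omega'}w^{p+1}$, while $V(t)\sim2^{-n}|\Sn|e^{nt}/n$. Hence the left side of \eqref{vol} is at least
\[
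\Theta'=2^n|\Sn|^{-1}\int_\Omega w^{p+1}dv_h .
\]
In particular $w\in L^{p+1}$, by Bishop's inequality. It remains to show that $\Theta'\ge\Theta$.

In case (I), test \eqref{wineq} with $w$. This gives $Y(\Omega,[h])\le4n(n-1)(\int w^{p+1})^{2/n}$. As $Y(\Sn,[h_c])=n(n-1)|\Sn|^{2/n}$, the claim follows.

In case (II), multiply a test function on $\R^n$ by a cutoff which vanishes within distance $\sigma$ of $\Lambda$ and equals $1$ beyond distance $2\sigma$. By H\"older's inequality, the resulting error in \eqref{wineq} is at most
\[
C\|w\|_{p+1}\,\sigma^{-2+(n-\delta)(n+2)/(2n)},
\]
which tends to $0$. So \eqref{wineq} holds on $\R^n$. The function $w-n(n-2)(-\Delta)^{-1}w^p$ is subharmonic and belongs to $L^{p+1}$, so it is nonpositive. The sharp Sobolev inequality, with constant $\frac{n(n-2)}4|\Sn|^{2/n}$, now gives
\[
\|w\|_{p+1}\le4|\Sn|^{-2/n}\|w\|_{p+1}^p .
\]
Since $w>0$, this says that $\Theta'\ge1$.
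\end{proof}

\subsection{Asymptotic isometries of hyperbolic space}

\begin{lemm}\label{frames}
On $\Hy$, let $t=-\log y$, or let $t=\dist(\cdot,K)-R_1$ with $K$ closed and convex and $R_1\ge1$. Assume that $\{t>0\}$ is connected. Let $\Phi:\{t>0\}\to\Hy$ be a $C^4$ map with $|\Phi^*g_\Hy-g_\Hy|_3\le\frac12e^{-\mu t}$. Then there is an isometry $I_0$ such that $I_0^{-1}\Phi$ is $Ce^{-\mu t}$-close to the identity in $C^4$ on $\{t\ge t_0\}$. Here $C$ and $t_0$ depend only on $d$.
\end{lemm}

\begin{proof}
The transformation law of the Christoffel symbols gives $|\nabla d\Phi|_2\le Ce^{-\mu t}$. Let $I(z)$ be the isometry which sends $z$ to $\Phi(z)$ and whose differential at $z$ is the orthogonal part of $d\Phi_z$. For a Killing field $\zeta$, put $\|\zeta\|_z=|\zeta(z)|+|\nabla\zeta(z)|$. Then
\[
\|I^{-1}dI(v)\|_z\le Ce^{-\mu t(z)}|v|\quad(v\in T_z\Hy),\qquad \|\zeta\|_z\le Ce^{\dist(z,z')}\|\zeta\|_{z'}.
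\]
The second inequality comes from the Jacobi equation.

Follow the gradient ray of $t$ from $z$. Along it $I$ converges to a limit $I_0(z)$. In the left-invariant metric defined by $\|\cdot\|_z$, the distance from $I(z)$ to $I_0(z)$ is at most
\[
C\int_0^\infty e^\sigma e^{-\mu(t(z)+\sigma)}d\sigma\le Ce^{-\mu t(z)}.
\]
Now push a fixed compact path in $\{t>0\}$ along the gradient flow for time $\sigma$. Its length becomes $O(e^\sigma)$, and it stays within distance $\sigma+O(1)$ of $z$. The variation of $I$ along it is therefore $O(e^{(2-\mu)\sigma})$, which tends to $0$. So $I_0$ is constant. This gives the estimate in $C^1$, and the bound on $\nabla d\Phi$ gives the rest.
\end{proof}

\section{Proof of Theorem \ref{collar}}\label{S4}

\subsection{Extension of the comparison map}
We treat two situations together. The second is used in Section \ref{S6}. In both, $\eps_i\to0$.
\begin{enumerate}[(A)]
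\item $g_{0,i}$ is an $\eps_i$-collar, $R_i\to\infty$, and $t=r-R_i$.
\item $(X_{0,i},g_{0,i})$ is $\eps_i$-pinched, with $\inj\ge1/\eps_i$ and an $(L,\delta)$-thin core $K_i$, and $t=\dist(\cdot,K_i)-R_1$. Here $L$, $\delta<n(n-2)/(n+2)$ and $R_1\ge1$ are fixed.
\end{enumerate}
We are given complete Einstein manifolds $(X_i,g_i^+)$ and smooth embeddings $\Phi_i:\{t>0\}\to X_i$ with
\begin{equation}\label{good}
|\Phi_i^*g_i^+-g_{0,i}|_4\le\tfrac12e^{-\mu t}.
\end{equation}

\begin{lemm}\label{extend}
Let $\eta>0$. For large $i$ there is a smooth embedding $\Phi_i'$ into $X_i$, defined on $\{t>-6\}$ in case {\rm(A)} and on $X_{0,i}$ in case {\rm(B)}, which equals $\Phi_i$ for large $t$ and satisfies $|(\Phi_i')^*g_i^+-g_{0,i}|_3\le\eta$.
\end{lemm}

\begin{proof}
\emph{Step 1: limits.}
Let $z_i$ be any points with $t(z_i)$ bounded. Along a subsequence, the metrics $g_{0,i}$ based at $z_i$ converge to $\Hy$. In case (A) the limit of $t$ is $-\log y$; we put $\Lambda=\emptyset$.

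In case (B) the limit of $t$ is $\dist(\cdot,K)-R_1$, where $K\subset\Hy$ is closed and convex and inherits the covering bound. Let $\Lambda$ be the ideal boundary of $K$. Its points are the endpoints of the rays in $K$ from a fixed point of $K$. Taking shadows of unit balls, we cover $\Lambda$ by $O(\sigma^{-\delta})$ balls of radius $\sigma$. Choose half-space coordinates with $\infty\notin\Lambda$. Then $\Omega=\R^n\setminus\Lambda$ is of type (II), and $e^{-t}=O(y)$ locally uniformly on $\Omega$. The set $\{t>0\}$ is connected, because it is homeomorphic to $\R\times(\Sn\setminus\Lambda)$ and $\dim\Lambda<n-1$.

In both cases \eqref{good} shows that a subsequence of $\Phi_i^*g_i^+$ converges in $C^3_{loc}(\{t>0\})$ to a metric to which Lemma \ref{volume} applies, with $\Theta=1$. Base $X_i$ at the image of a fixed point of $\{t>0\}$. By that lemma and the remark after (R2), $X_i$ converges smoothly to $\Hy$. The maps $\Phi_i$ are then locally bounded in $C^5$, so a subsequence converges in $C^4_{loc}$ to a map $\Phi_\infty$. By Lemma \ref{frames}, we may identify the two copies of $\Hy$ so that
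\begin{equation}\label{close}
\Phi_\infty\text{ is $Ce^{-\mu t}$-close to the identity in $C^4$ on }\{t\ge t_0\}.
\end{equation}
We refer to these identifications as the \emph{charts at $z_i$}.

\smallskip
\emph{Step 2: construction of $\Phi_i'$.}
Fix a large number $T$. In case (A) consider points $z$ with $t(z)>-8$, and in case (B) consider all $z$. Let $z^*$ be a nearest point of $\{t\ge T\}$, chosen in a Borel way. Then $\dist(z,z^*)\le T+C$. In case (B) this holds because, by the covering bound, $K_i$ contains no ball of a certain radius depending only on $d$, $L$ and $\delta$. For large $i$ define
\[
F_i(z)=\exp_{\Phi_i(z^*)}\big(d\Phi_i(\exp_{z^*}^{-1}z)\big).
\]
Thus $F_i=\Phi_i$ on $\{t\ge T\}$. Geodesics of $\Hy$ diverge at most at rate $e^\sigma$. Hence, by \eqref{close}, in any of the above charts and on compact sets,
\begin{equation}\label{C0}
\limsup_{i\to\infty}\,\sup_z\dist(F_i(z),z)\le Ce^{(1-\mu)T}.
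\end{equation}

We smooth $F_i$ by the center of mass construction \cite{Ka}. Let $b\ge0$ be a smooth function supported in $[0,1)$ which is a positive constant near $0$. On $\{-7<t<T+2\}$ in case (A), and on $\{t<T+2\}$ in case (B), let $\bar F_i(z)$ be the zero near $F_i(z)$ of the vector field
\[
q\longmapsto\int b(\dist(z,z'))\exp_q^{-1}F_i(z')\,dv(z').
\]
For the identity map of $\Hy$ the zero is $q=z$, and it is nondegenerate. Derivatives in $(z,q)$ do not fall on $F_i$. So \eqref{C0} and the implicit function theorem show that, for large $i$, the map $\bar F_i$ is smooth and is $Ce^{(1-\mu)T}$-close to the identity in $C^4$ in the charts.

On $\{T\le t\le T+1\}$, interpolate from $\bar F_i$ to $\Phi_i$ along short geodesics, using a cutoff function with bounded derivatives. This defines $\Phi_i'$, which equals $\Phi_i$ on $\{t\ge T+1\}$. For large $i$ it is still $Ce^{(1-\mu)T}$-close to the identity in $C^4$ in the charts. The sequence $z_i$ was arbitrary, so together with \eqref{good} we obtain
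\[
\limsup_{i\to\infty}\,\sup|(\Phi_i')^*g_i^+-g_{0,i}|_3\le Ce^{(1-\mu)T}.
\]
Choose $T$ so that the right side is smaller than $\eta$ and than a small dimensional constant.

\smallskip
\emph{Step 3: injectivity.}
Suppose that $p_i=\Phi_i'(z_i)=\Phi_i'(z_i')$ with $z_i\ne z_i'$, along a subsequence. Since $\Phi_i$ is injective, we may assume that $t(z_i)\le T+1$. After passing to a further subsequence there are three cases.

If $\dist(z_i,z_i')$ is bounded, both points lie in the chart at $z_i$. There $\Phi_i'$ is $C^1$-close to the identity, a contradiction.

If $t(z_i')\to\infty$, then by \eqref{good} the images under $\Phi_i$ of large balls about $z_i'$ contain large balls about $p_i$. These contain $\Phi_i(z_i^*)$, although $\dist(z_i^*,z_i')\to\infty$. This contradicts the injectivity of $\Phi_i$.

Finally, suppose that $t(z_i')$ is bounded and $\dist(z_i,z_i')\to\infty$. Restrict $\Phi_i$ to disjoint, slowly growing balls about $z_i$ and $z_i'$, intersected with $\{t>0\}$. This gives two sequences of embeddings with disjoint images. Each satisfies Lemma \ref{volume} with the same points $p_i$ and with $\Theta=1$. Adding the two estimates \eqref{vol} contradicts Bishop's inequality.
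\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Theorem \ref{collar}]
By \eqref{FG} and Definition \ref{def}, there is an identification $\Phi_0$ of neighborhoods of infinity, inducing the identity on $M$, with $|\Phi_0^*g^+-g_0|_4=O(e^{-\mu r})$. Call a level $R$ \emph{good} if there is an embedding $\Phi:\{r>R\}\to X$ such that
\[
|\Phi^*g^+-g_0|_4\le\tfrac12e^{-\mu(r-R)},\qquad \dist(\Phi,\Phi_0)\to0\quad\text{as }r\to\infty.
\]
All sufficiently large levels are good.

We claim that there are $\eps_0,R_0$, depending only on $d$, such that on an $\eps_0$-collar, if $R\ge R_0$ is good, then so is $R-1$. Otherwise we are in situation (A), with $R_i$ good and $R_i-1$ not good. Fix a small $\eta$. Lemma \ref{extend} gives embeddings of $\{r>R_i-6\}$ to which Lemma \ref{gauge} applies. That lemma gives embeddings $\Psi_i$ of $\{r>R_i-2\}$, asymptotic to $\Phi_i$, with
\[
|\Psi_i^*g_i^+-g_{0,i}|_4\le C(\eta+\eps_i)e^{-\mu(r-R_i+6)}.
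\]
If $\eta$ is small and $i$ is large, then $R_i-1$ is good. This contradiction proves the claim.

By descending induction, $R_0$ is good. The corresponding embedding is asymptotic to $\Phi_0$. So it is proper on $\{r\ge R_0+1\}$ and induces the identity on $M$. Being also an open map, it contains a neighborhood of infinity in its image.
\end{proof}

\section{Proof of Theorem \ref{compact}}\label{S5}

Let $\Theta_*=(Y_*/Y(\Sn,[h_c]))^{n/2}$. The hypersurfaces $\Sigma_i=\Psi_i(\{r=R_0+1\})$ have diameter at most a constant $C$. Fix $q_i\in\Sigma_i$, and let $E_i=\Psi_i(\{r>R_0+1\})$.

We can apply Lemma \ref{volume} as follows. In case (a), apply it for each large $i$ to the constant sequence $X_i$, using \eqref{FG}. In case (b), Theorem \ref{collar} shows that a subsequence of $\Psi_i^*g_i^+$ converges in $C^3_{loc}$ to a metric $g$ with $|g-g_0|_3=O(e^{-\mu r})$. Then
\begin{equation}\label{limitend}
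|g-g_h|_3=O(\rho^\mu),
\end{equation}
and the lemma applies to the embeddings $\Psi_i$ near infinity.

Suppose that, along a subsequence, the core contains a point $p_i$ at distance exactly $\ell$ from $\Sigma_i$. Every path from $p_i$ to $E_i$ crosses $\Sigma_i$, so
\[
B(p_i,t)\cap E_i\subset B(q_i,t-\ell+C).
\]
By \eqref{vol} and Bishop's inequality, $\Theta_*\le e^{-n(\ell-C)}$. This bounds $\ell$, and hence the diameters of the cores. Lemma \ref{volume} also gives
\begin{equation}\label{noncollapse}
\liminf_i\vol B(p_i,1)\ge\Theta_*V(1)
\end{equation}
for all $p_i$ at bounded distance from $q_i$. This proves the first assertion.

Choose $\delta_0(d)$ small. Under $(1')$, the estimate \eqref{noncollapse} and (R2) bound the curvature at bounded distance from $q_i$. Under $(1'')$, the same follows from (R1). By the Cheeger--Gromov theorem and the Einstein equation, a subsequence of $(X_i,g_i^+,q_i)$ converges smoothly to a complete Einstein manifold $X_\infty$.

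The maps $\Psi_i$ subconverge in $C^4_{loc}$ to an embedding $\Psi_\infty$ of $\{r>R_0\}$ into $X_\infty$. The cores have bounded diameter, so they converge to a compact domain with boundary $\Psi_\infty(\{r=R_0+1\})$. They are diffeomorphic to this domain for large $i$. Both $X_i$ and $X_\infty$ are obtained by attaching a product end, so they are diffeomorphic. In case (b), \eqref{limitend} shows that the limit has a $C^2$ compactification with boundary metric $h$. \qed

\section{Uniqueness of pinched fillings}\label{S6}

\begin{proof}[Proof of Theorems \ref{unique} and \ref{thin}]
A simply connected $\eps$-pinched manifold is a Cartan--Hadamard manifold, and a point is a $(1,0)$-thin core. So it suffices to prove Theorem \ref{thin}. Suppose that it fails for a sequence $(X_{0,i},g_{0,i})$ with $\eps_i\to0$, thin cores $K_i$, and different fillings $(X_i,g_i^+)$.

The distance from $K_i$ is $C^{1,1}$ outside $K_i$. By Hessian comparison, the principal curvatures of its level set at distance $r_1$ are $1+O(\eps_i+e^{-r_1})$. Fix $r_1=r_1(d)$ large, and approximate this level set by a smooth hypersurface with the same bounds. By the Riccati equation and \eqref{FG}, its exterior is an $\eps_0$-collar with the given conformal infinity for large $i$. Theorem \ref{collar} now places us in situation (B), with $R_1=R_0+r_1+1$.

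Fix a small $\eta$. For large $i$, Lemma \ref{extend} gives an embedding $\Phi_i':X_{0,i}\to X_i$ with $|(\Phi_i')^*g_i^+-g_{0,i}|_3\le\eta$. The pulled back metric is complete, so $\Phi_i'$ is a diffeomorphism. We drop the index $i$.

Repeat the construction of the harmonic gauge in Lemma \ref{gauge} on all of $X_0$, with $\chi\equiv1$ and with $\omega=1$ off the collar. We obtain a diffeomorphism $\Psi:X_0\to X$, inducing the identity on $M$, such that $k=\Psi^*g^+-g_0$ satisfies \eqref{gauged}. Thus $\|k\|_{C^{2,\alpha}}\le C\eta$ and $k\in C^{2,\alpha}_{\rho^\mu}$, and
\begin{equation}\label{quad}
Pk=Q(k),
\end{equation}
where $Q$ is at least quadratic in $(k,\nabla k,\nabla^2k)$.

On multiples of the metric, $P$ acts as $-\Delta+2n$. For compactly supported trace-free tensors $v$, Koiso's identity \cite{Ko} gives
\[
\int|\nabla v|^2\ge\int\big(n|v|^2+\langle\mathring Rv,v\rangle\big),
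\]
where $\mathring Rv=v+O(\eps)|v|$ is the action of the curvature. Since $P=\nabla^*\nabla-2\mathring R$, we get $P\ge n-1-C\eps$ on $L^2$. Hence
\begin{equation}\label{H2}
\|v\|_{H^2}\le C\|Pv\|_{L^2}\quad\text{for all symmetric }v\in H^2,
\end{equation}
with $C=C(d)$.

By (L1), $P$ is therefore an isomorphism for every weight $\rho^\beta$ with $0<\beta<n$. Iterating \eqref{quad} gives $k\in C^{2,\alpha}_{\rho^\beta}$ for all $\beta<n$, so $k\in H^2$. Now \eqref{quad} and \eqref{H2} give $\|k\|_{H^2}\le C\eta\|k\|_{H^2}$. For small $\eta$ this forces $k=0$. The two fillings are then the same, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Lemma \ref{volume}, applied to a constant sequence, gives the inequality of Li, Qing and Shi \cite{LQS}: $\vol B(p,t)\ge\Theta_*V(t)$ for all $p$ and $t$. If $\delta_0$ is small, the given filling is therefore $\eps$-pinched. Under $(1')$ this follows from (R2), and under $(1'')$ from the remark after (R2). Its universal cover is then diffeomorphic to $\R^d$. As $M$ is simply connected, each sheet of the covering contributes a separate end. So there is only one sheet, and Theorem \ref{unique} applies.
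\end{proof}

\section{Pinched fillings far from the round sphere}\label{S7}

We superimpose small oscillations at many widely separated scales, by a two-scale construction of the kind used in homogenization. Their effects on the conformal class accumulate, but their effects on the curvature of the filling do not.

\subsection{A periodic Einstein metric}
Let $\omega=\min\{y^{3/4},y^{-1/2}\}$. Let $\mathcal B^m$ be the subspace of $C^{m,\alpha}_\omega(\Hy)$ consisting of the symmetric tensors whose components in the frame $y\partial_y,y\partial_{x_a}$ depend only on $(y,x_1)$ and are $2\pi$-periodic in $x_1$. We identify tensors with their matrices in this frame. Let $\mathcal T$ be the space of constant, tangential, trace-free symmetric matrices. Let $J\in\mathcal T$ be diagonal, with $J_{22}=1$, $J_{33}=-1$ and all other entries zero. Fix a cutoff function $\chi(y)$ which is $1$ near $0$ and vanishes for large $y$.

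\begin{lemm}\label{cell}
For small $\tau$ there are Einstein metrics $y^{-2}G_\tau(y,x_1)$ with
\[
G_\tau^{-1}=I+\chi(y)(\tau\cos x_1\,J+c_\tau)+v_\tau.
\]
Here $c_\tau\in\mathcal T$ is diagonal, and $(c_\tau,v_\tau)\in\mathcal T\times\mathcal B^{10}$ depends smoothly on $\tau$ and vanishes at $\tau=0$.
\end{lemm}

\begin{proof}
Use $g_\Hy$ as the background metric in $\cE$. If $G^{-1}=I+u$ with $u\in\mathcal T$, then $y^{-2}G$ is hyperbolic, and a direct calculation gives $\mathcal V=0$. Hence $\cE=O(y)$ near $y=0$ when $u$ is a $\mathcal T$-valued function of $x_1$. So our ansatz defines a smooth map $(\tau,c,v)\mapsto\cE(y^{-2}G)\in\mathcal B^8$. We claim that $(c,v)\mapsto P(\chi c+v)$ is an isomorphism from $\mathcal T\times\mathcal B^{10}$ to $\mathcal B^8$. Averaging in $x_1$ commutes with $P$, so we may treat the averaged and mean zero parts separately.

If $f$ has mean zero, then \eqref{iso} gives a unique solution of $Pv=f$ in $C^{10,\alpha}_{y^{3/4}}$. It is periodic and has mean zero. So for $y\ge1$,
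\[
|v|\le C\sup_{x_1}|\partial_{x_1}^2v|\le Cy^{-2+3/4},
\]
and the Schauder estimates give $v\in\mathcal B^{10}$.

On tensors depending only on $y$, we have $P=-\theta^2+n\theta+\mathsf M$ with $\theta=y\partial_y$. The symmetric matrix $\mathsf M$ vanishes on $\mathcal T$ and has eigenvalues $n+1$ and $2n$ on $\mathcal T^\perp$ \cite[\S2]{GL}. On $\mathcal T^\perp$ the indicial roots lie outside $(-1,n+1)$, so $P$ is invertible with weight $\omega$. On $\mathcal T$, the unique solution of $Pu=f$ which decays at infinity is given by
\[
\theta u=\int_y^\infty(y/y')^nf(y')\frac{dy'}{y'}=O(\omega),\qquad u(\infty)=0.
\]
It has the form $\chi c+v$ with $c=u(0)$. This proves the claim.

The implicit function theorem now solves $\cE=0$, and the solutions are Einstein by Section \ref{S2}. By uniqueness they are invariant under $x_a\mapsto-x_a$ for each $a\ge2$, so $c_\tau$ is diagonal.
\end{proof}

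Fix a small $\eps$. Choose $\tau_0>0$ so small that the metrics of Lemma \ref{cell} have $\sup|W|<\eps$ for $0\le\tau\le\tau_0$. For $2\le a\le n$, put
\[
\psi_a(x_1)=\tfrac12\log\big(G_{\tau_0,aa}/G_{\tau_0,11}\big)(0,x_1).
\]
Then $\psi_2-\psi_3$ is not constant.

\subsection{Adding one oscillation}
Let $Q'\Subset Q$ be boxes in a stereographic chart of $\Sn$.

\begin{lemm}\label{add}
Let $\eps$ and $\tau_0$ be sufficiently small, depending only on $d$. Let $g_0$ be a CCE metric on the ball with $\sup|W|<\eps$, whose conformal infinity is represented on $Q$ by
\[
h=dx_1^2+\sum_{a\ge2}e^{2\phi_a(x_1)}dx_a^2 .
\]
Then for all large $\lambda$ there is a CCE metric on the ball with $\sup|W|<\eps$, whose conformal infinity has the same form on $Q'$ with $\phi_a(x_1)$ replaced by $\phi_a(x_1)+\psi_a(\lambda x_1)$. These metrics converge to $g_0$ on compact sets as $\lambda\to\infty$.
\end{lemm}

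\begin{proof}
Write $g_0=y^{-2}(dy^2+h_y)$ near the boundary. Put $\vartheta^0=dy$, $\vartheta^1=dx_1$ and $\vartheta^a=e^{\phi_a}dx_a$ for $a\ge2$. Let $\tau(x)\in[0,\tau_0]$ be smooth, supported in $Q$, and equal to $\tau_0$ on $Q'$. Let $\chi_0(y)$ be supported in the collar and equal to $1$ near $y=0$. Define
\[
\tilde g=g_0+\chi_0(y)\,y^{-2}\sum_{a,b}(G_{\tau(x)}-I)_{ab}(\lambda y,\lambda x_1)\,\vartheta^a\vartheta^b .
\]
Let $m=\min\{1,(\lambda y)^{-1/2}\}$. The following estimates hold in $C^6$ on unit balls, with constants depending on $g_0$ but not on $\lambda$.

Freeze $\tau$ and the $\phi_a$ at the center of a unit ball on which $\chi_0=1$. Then $g_0=\hat g+O(y)$, where $\hat g$ is hyperbolic. Also $\tilde g-g_0=\hat k+O(ym)$, where $\hat k=O(m)$ and $\hat g+\hat k$ is the pullback of a metric of Lemma \ref{cell} by a linear map. The three metrics $g_0$, $\hat g$ and $\hat g+\hat k$ are Einstein. Taking a second difference of the Einstein operator therefore gives
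\begin{equation}\label{error}
|\Ric[\tilde g]+n\tilde g|_4\le Cym\le C\lambda^{-1/2}y^{1/2}.
\end{equation}
On the remaining balls $y$ is bounded below, and \eqref{error} is immediate.

For $y\le\lambda^{-1/2}$, the metric $\tilde g$ is locally $o(1)$-close to one of the periodic metrics. Elsewhere it is $o(1)$-close to $g_0$. Thus $\limsup_{\lambda\to\infty}\sup|W[\tilde g]|<\eps$. Moreover $|\tilde g-g_0|_4\le C(d)\tau_0+o(1)$.

For fixed $\lambda$ we have $\tilde g=g_{h'}+O(y^{3/4})$, where $h'$ is a smooth metric which is conformal on $Q'$ to the required one. Interpolate between $\tilde g$ and $g_{h'}$ on $y_*\le y\le2y_*$, and use $g_{h'}$ for $y\le y_*$. If $y_*=y_*(\lambda)$ is small enough, the bound $C\lambda^{-1/2}y^{1/2}$ in \eqref{error} and the estimates after it persist. Now $\tilde g$ is smoothly conformally compact, and $\Ric[\tilde g]+n\tilde g=O(y^3)$.

Let $r$ be the $g_0$-distance from a fixed point, so that $e^{-r}$ is comparable to $y$. The coefficients of $P_{\tilde g}$ are within $C(d)\tau_0+o(1)$ of those of $P_{g_0}$. By Lemma \ref{linear}(b), the Schauder estimates and (L1), the operator $P_{\tilde g}:C^{2,\alpha}_{e^{-r/2}}\to C^{0,\alpha}_{e^{-r/2}}$ is invertible, uniformly in $\lambda$. By \eqref{error} and the contraction principle, the equation $\cE(\tilde g+v)=0$ with background $\tilde g$ has a solution with $\|v\|_{C^{2,\alpha}_{e^{-r/2}}}\le C\lambda^{-1/2}$.

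The metric $\tilde g+v$ is Einstein, and it has $\sup|W|<\eps$ for large $\lambda$. Iterating (L1) as in Section \ref{S6} gives $v\in C^{2,\alpha}_{y^{5/2}}$. So $\tilde g+v$ has a $C^2$ compactification with boundary metric $h'$.
\end{proof}

\subsection{Proof of Theorem \ref{examples}}
We may assume that $\eps$ is small. Fix $N$. Start from hyperbolic space and apply Lemma \ref{add} $N$ times, on a fixed chain of nested boxes ending in a box $Q_*$. We obtain CCE metrics with $\sup|W|<\eps$, as close as we like to $g_\Hy$ on a given compact set. Their conformal infinities are represented on $Q_*$ by
\[
h=dx_1^2+\sum_{a\ge2}e^{2\phi_a}dx_a^2,\qquad \phi_a=\sum_{j=1}^N\psi_a(\lambda_jx_1).
\]
Take a sequence of such metrics with $\lambda_1\to\infty$ and $\lambda_{j+1}/\lambda_j\to\infty$. For every continuous periodic function $F$, the functions $F(\lambda_1x_1,\dots,\lambda_Nx_1)$ converge weakly to the mean of $F$. This follows by approximating $F$ by trigonometric polynomials.

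\smallskip
\emph{The Yamabe constant.}
Let $\bar\phi$ be the average of $\phi_2,\dots,\phi_n$. On $Q_*$ the metrics $e^{-2\bar\phi}h$ are uniformly equivalent to the flat metric, and their scalar curvature is
\[
-e^{2\bar\phi}\sum_{a\ge2}(\phi_a'-\bar\phi')^2.
\]
A fixed test function supported in $Q_*$ therefore gives $Y(\Sn,[h])\le C-c\lambda_N^2\to-\infty$.

\smallskip
\emph{The dilatation.}
Suppose that, along a subsequence, there are $\mathcal K$-quasiconformal homeomorphisms onto the round sphere. After stereographic projection they give embeddings $f:Q_*\to\R^n$, which we may take to preserve orientation. Put $\phi_1=0$ and $c_a=\exp(\sum_b\phi_b-n\phi_a)$. Then
\begin{equation}\label{qc}
c_a(x_1)\,|\partial_af|^n\le\mathcal K\det\partial f,\qquad a=1,\dots,n.
\end{equation}
For fixed $N$, these maps are uniformly quasiconformal for the flat metric. Normalize them by similarities. A subsequence then converges locally uniformly, and weakly in $W^{1,n}_{loc}$, to a quasiconformal embedding $f_\infty$. The Jacobians converge as distributions, and $\det\partial f_\infty>0$ almost everywhere \cite{Va,Re}.

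Write $\langle\cdot\rangle$ for the weak limit of a coefficient. For $a\ge2$, the field $c_a\partial_af=\partial_a(c_af)$ converges weakly to $\langle c_a\rangle\partial_af_\infty$. For a smooth field $\xi$, use the inequalities
\begin{align*}
c_a|\partial_af|^n&\ge c_a\big(|\xi|^n+n|\xi|^{n-2}\xi\cdot(\partial_af-\xi)\big)\qquad(a\ge2),\\
c_1|\partial_1f|^n&\ge n\,\xi\cdot\partial_1f-(n-1)c_1^{-1/(n-1)}|\xi|^{n/(n-1)}.
\end{align*}
Pass to the limit and optimize over $\xi$. We find that \eqref{qc} holds for $f_\infty$, with $c_a$ replaced by $\langle c_a\rangle$ for $a\ge2$, and with $c_1$ replaced by $\langle c_1^{-1/(n-1)}\rangle^{1-n}$.

Multiply these $n$ inequalities, and use Hadamard's inequality and $c_1^{-1}=\prod_{a\ge2}c_a$. With $\gamma_a=\exp(\sum_{b\ge2}\psi_b-n\psi_a)$, and with a bar denoting the mean over a period, we obtain
\[
\mathcal K^n\ge\Pi^N,\qquad
\Pi=\prod_{a\ge2}\overline{\gamma_a}\ \Big/\ \Big(\overline{\textstyle\prod_{a\ge2}\gamma_a^{1/(n-1)}}\Big)^{n-1}.
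\]
Since $\gamma_2/\gamma_3$ is not constant, H\"older's inequality gives $\Pi>1$. Choose $N$ with $\Pi^N>\mathcal K^n$. Then all late members of the sequence have the required properties. \qed

\end{document}
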